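\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hi}{\mathbf{H}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Df}{\mathcal{D}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\px}{\partial_x}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\diff}{\,\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Vorticity fronts and breaking on the cubic timescale]{On vorticity fronts and the Burgers-Hilbert equation: sharp approximation and breaking on the cubic timescale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper proves that small-slope Euler vorticity fronts are approximated by the Burgers-Hilbert equation on cubic timescales for data in $H^s$, for every $s>3/2$. Convergence holds with no loss of derivatives, and the optimal error costs exactly one derivative. We also prove that the cubic timescale is sharp when $s$ is close to $3/2$: there are smooth Burgers-Hilbert solutions, initially of size $O(\ve)$ in $H^s$, that break at time $\ve^{-2}+O(1)$. As a consequence, the cubic asymptotic equation for the fronts has $H^s$-solutions that blow up in finite time.
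\end{abstract}

\maketitle

\section{Introduction}

A vorticity front in a planar incompressible Euler flow is a curve $y=\vp(x,t)$ across which the vorticity jumps between two constant values. Write
\[
Df(x,x')=\frac{f(x)-f(x')}{x-x'},\qquad \Hi f(x)=\frac1\pi\,\mathrm{p.v.}\!\int\frac{f(x')}{x-x'}\diff x',\qquad |\px|=\Hi\px .
\]
In suitable units, the front satisfies \cite{HMSZ}
\begin{equation}\label{cde}
\vp_t+m\vp\vp_x+\mathcal N[\vp]=\Hi\vp,\qquad
\mathcal N[\vp]=\frac1{2\pi}\int\big[\vp_x(x)-\vp_x(x')\big]\log\big[1+(D\vp)^2\big]\diff x',
\end{equation}
where $m$ is the ratio of the sum of the two vorticities to their difference. Biello and Hunter \cite{BH} found by formal expansions that \eqref{cde} and the Burgers-Hilbert equation
\begin{equation}\label{bh}
u_t+\sqrt{m^2+1}\,uu_x=\Hi u
\end{equation}
have the same small-amplitude solutions $\ve e^{t\Hi}v(x,\ve^2t)$ to leading order. The profile $v(x,\tau)$ solves
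\begin{equation}\label{cub}
v_\tau+\kappa\,\mathcal N_3[v]=0,\qquad
\mathcal N_3[v]=\frac12\px\Big\{v^2|\px|v-v|\px|v^2+\frac13|\px|v^3\Big\},
\end{equation}
where $\kappa=m^2+1$ and $\mathcal N_3$ is the cubic part of $\mathcal N$. This asymptotic equation, also called the filamentation equation, goes back in another form to Dritschel \cite{Dr}.

Hunter, Moreno-Vasquez, Shu, and Zhang \cite{HMSZ} justified the approximation by a modified energy method. They obtained an error $O(\ve^2)$ in $H^n$ for $0\le t\le T/\ve^2$, provided that $v\in C([0,T];H^{n+5})$, where $n\ge3$ is an integer ($n\ge2$ for \eqref{bh} alone). In this paper, we replace $n$ by any real $s>3/2$ and reduce the five extra derivatives to one, which is optimal. If one asks only for an error $o(\ve)$, then no extra derivatives are needed (Theorems~\ref{thm:approx} and~\ref{thm:compare}). We then show that, for $s$ close to $3/2$, the time interval cannot be enlarged either: $v$ can blow up at a finite time $T^*$, and the Burgers-Hilbert solution can break at time $T^*/\ve^2+O(1)$ (Theorem~\ref{thm:break}).

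The lower bound $c\ve^{-2}$ for the lifespan of small $H^2$-solutions of \eqref{bh} is due to Hunter and Ifrim \cite{HI}. A second proof is given in \cite{HITW}, with the remark that it extends to $s>3/2$. Singularity formation is known for steep data \cite{BNR,CCG,SW,Ya}. Numerical solutions indicate that small data break on the cubic timescale \cite{BH,HI}, but we know of no earlier upper bound for their lifespan. For \eqref{cub}, Dritschel, Constantin, and Germain \cite{DCG} conjectured finite-time blow-up on the basis of computations in the periodic case. The local theory for $s>3/2$ is treated in \cite{AA} for \eqref{cde} with $m=0$, and in \cite{CDG} for the periodic form of \eqref{cub}; see also \cite{Ca}.

\section{Statement of the main theorems}

We write $H^s=H^s(\R)$, $H^\infty=\bigcap_sH^s$, and $\P=(\mathbf I+i\Hi)/2$, and a star on a function denotes its complex conjugate. As in \cite{HMSZ}, we treat \eqref{cde} and \eqref{bh} as special cases of
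\begin{equation}\label{gen}
\vp_t+\rho\vp\vp_x+\sigma\mathcal N[\vp]=\Hi\vp,\qquad \kappa=\rho^2+\sigma,
\end{equation}
with fixed $\rho,\sigma\in\R$. In Section~\ref{sec:ode} we check that, for $s>3/2$ and $v_0\in H^s$, equation \eqref{cub} has a unique maximal solution $v\in C([0,T^*(v_0));H^s)$ with $v(0)=v_0$.

\begin{theorem}\label{thm:approx}
Fix $s>3/2$ and $M,T>0$. There are $C,\ve_0>0$ with the following property. Let $v\in C([0,T];H^s)$ solve \eqref{cub} with $\sup_\tau\|v\|_{H^s}\le M$, and let $\ve>0$ and $\vp_0\in H^s$ satisfy
\[
\ve_1:=\ve+\|\vp_0-v(0)\|_{H^s}\le\ve_0 .
\]
Then \eqref{gen} has a unique solution $\vp\in C([0,T/\ve^2];H^s)$ with $\vp(0)=\ve\vp_0$. It satisfies $\|\vp(t)\|_{H^s}\le C\ve$ and
\begin{equation}\label{rate}
\sup_{0\le t\le T/\ve^2}\big\|\vp(t)-\ve e^{t\Hi}v(\ve^2t)\big\|_{H^r}\le C\ve\ve_1\Big(1+\sup_{0\le\tau\le T}\|v\|_{H^{r+1}}\Big),\qquad 0\le r\le s.
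\end{equation}
Moreover, for fixed $v$, the left-hand side of \eqref{rate} with $r=s$ is $o(\ve)$ as $\ve_1\to0$.
\end{theorem}

The next theorem compares the Euler front with the Burgers-Hilbert solution. It also shows that neither the power of $\ve$ nor the extra derivative in \eqref{rate} can be improved.

\begin{theorem}\label{thm:compare}
Let $s>3/2$, $\kappa=m^2+1$, $v_0\in H^s$, and $0<T<T^*(v_0)$. Let $\vp$ and $u$ solve \eqref{cde} and \eqref{bh} with data $\ve v_0+O(\ve^2)$ in $H^s$. For small $\ve$, both solutions exist on $[0,T/\ve^2]$, and uniformly on this interval
\[
\|\vp-u\|_{H^s}=o(\ve),\qquad \|\vp-u\|_{H^{s-1}}=O(\ve^2).
\]
If $v_0\in H^{s+1}$, then $\|\vp-u\|_{H^s}=O(\ve^2)$.

If both data equal $\ve v_0\ne0$, then $\liminf_{\ve\to0}\ve^{-2}\sup_t\|\vp-u\|_{L^2}>0$, and there is $v_0\in\bigcap_{r<s+1}H^r$ for which $\ve^{-2}\sup_t\|\vp-u\|_{H^s}\to\infty$.
\end{theorem}

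Our last theorem shows that the restriction $T<T^*$ reflects an actual breakdown.

\begin{theorem}\label{thm:break}
There are $s_*>3/2$ and $C>0$ such that the following hold.
\begin{enumerate}
\item For every sufficiently small $\ve>0$ there is $u_0^\ve\in H^\infty$, with $\|u_0^\ve\|_{H^{s_*}}\le C\ve$, whose solution of \eqref{bh} has a lifespan $T_\ve$ with
\[
\ve^{-2}\le T_\ve\le\ve^{-2}+1,\qquad \inf_xu_x(x,t)\to-\infty\quad\text{as }t\uparrow T_\ve .
\]
\item Along a sequence $\ve\to0$, the functions $u^\ve_0/\ve$ converge to some $v_0\in H^{s_*}$ in $H^s$ for all $s\in(3/2,s_*)$. For each such $s$, the corresponding $H^s$-solution of \eqref{cub} with $\kappa=m^2+1$ has $T^*(v_0)=1$, and for $\tau$ close to $1$
\[
C^{-1}(1-\tau)^{-1/2}\le\|v_x+i\Hi v_x\|_{L^\infty}\le C(1-\tau)^{-1/2}.
\]
\end{enumerate}
\end{theorem}

Thus, for $3/2<s\le s_*$, the shortest lifespan of Burgers-Hilbert solutions with $\|u_0\|_{H^s}\le\ve$ is comparable to $\ve^{-2}$. For $s<3/2$ there is no such lower bound, because the scaling $u\mapsto\lambda^{-1}u(\lambda x,t)$ preserves the lifespan and sends the $H^s$-norm to zero as $\lambda\to\infty$. Theorems~\ref{thm:approx} and~\ref{thm:break} also imply that the slope of the Euler front with data $\ve v_0$ is amplified, before time $\ve^{-2}$, by a factor that tends to infinity as $\ve\to0$.

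The exponent $s_*$ produced by our proof is close to $3/2$. We do not prove that the cubic timescale is sharp for data that are small in higher norms, such as $H^2$, or that \eqref{cub} blows up from $C^\infty$ data. We also do not treat $s=3/2$.

Theorems~\ref{thm:approx} and~\ref{thm:compare} are proved in Section~\ref{sec:avg}. In the spirit of Ebin and Marsden \cite{EM}, we write \eqref{gen} in Lagrangian variables as an analytic ODE. After the change of variable $x\mapsto x+\rho\Hi\vp$ introduced in \cite{HI}, classical averaging applies.

Theorem~\ref{thm:break} is proved in Sections~\ref{sec:ms} and~\ref{sec:exp} by running time backward. We start from data that are about to break and show that the slope decays like $t^{-1/2}$, because each spatial scale is stretched by the larger ones. The slope depends slowly on $\log|x|$, through $|x|^\alpha$ with $\alpha$ small. This device is due to Elgindi \cite{El}, and cascades in which outer scales deform inner ones were used by C\'ordoba, Mart\'inez-Zoroa, and Zheng \cite{CMZ}, in both cases for the three-dimensional Euler equations. The appendices contain an integral identity and a standard breaking argument.

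The letters $c,C$ denote positive constants that are independent of $\ve$ and may vary between occurrences.

\section{Lagrangian formulation and averaging}\label{sec:avg}

\subsection{Diffeomorphisms}
Fix $s>3/2$, and let
\[
\Df_M=\{X:\|X-\id\|_{H^s}\le M,\ X'\ge1/M\},\qquad \Df=\bigcup_M\Df_M .
\]
We use two standard facts \cite{BV,IKT}. First, $\Df$ is a topological group, and composition $H^r\times\Df\to H^r$ is continuous for $0\le r\le s$. Second, the flow of a velocity in $C([0,T];H^s)$ belongs to $C^1([0,T];\Df)$.

The corresponding bounds are uniform. For $X\in\Df_M$, composition with $X^{\pm1}$ has norm at most $C(M)$ on $H^r$, $0\le r\le s$. This is clear for $r\le1$, and follows in general by the chain rule and induction. The flow stays in some $\Df_M$, with $M$ depending only on $T$ and the norm of the velocity, by the $H^s$-estimate for the transport equation satisfied by $X^{-1}-\id$. Finally, since $\Df_M$ is convex, the mean value formula gives
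\begin{equation}\label{comp}
\|f\circ X-f\circ Y\|_{H^r}\le C(M)\|f\|_{H^{r+1}}\|X-Y\|_{H^s},\qquad X,Y\in\Df_M,\quad 0\le r\le s.
\end{equation}

\subsection{Analyticity of the nonlinearity}\label{sec:ode}
We have $\mathcal N[f]=\mathcal A[f]f_x-\mathcal B[f]$ and $\mathcal N_3[f]=a[f]f_x-b[f]$, where
\begin{align*}
(\mathcal A[f],\mathcal B[f])&=\frac1{2\pi}\int\log\big[1+(Df)^2\big]\,(1,f_x(x'))\diff x',&
(a[f],b[f])&=\frac1{2\pi}\int(Df)^2\,(1,f_x(x'))\diff x'.
\end{align*}
We also set $\mathcal K[f,g]=\frac1\pi\int Df\,g_x(x')\diff x'$. An integration by parts gives $\mathcal K[f,f]=a[f]$. For an operator $F$, we write $F_X[f]=F[f\circ X^{-1}]\circ X$, and similarly for $\mathcal K_X$.

\begin{lemma}\label{lem:analytic}
The operators $\Hi_X,\mathcal A_X,\mathcal B_X,a_X,b_X,\mathcal K_X$ are real analytic $H^s$-valued functions of $X\in\Df_M$ and of their arguments in a ball of $H^s$ of radius $c(M)$. Their derivatives of each order are bounded there, and the derivative of $\Hi_Xf$ with respect to $X$ in the direction $\eta$ is $\mathcal K_X[\eta,f]$. Except for $\mathcal A_X$ and $\mathcal B_X$, the radius is arbitrary.
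\end{lemma}

\begin{proof}
We claim that
\begin{equation}\label{multi}
\Big\|\int Df_1\cdots Df_n\;g(x')\diff x'\Big\|_{H^s}\le C^n\|g\|_{H^{s-1}}\prod_{j=1}^n\|f_j\|_{H^s},\qquad n\ge1,
\end{equation}
and that the same holds for $g=1$ and $n\ge2$, with the norm of $g$ omitted. For $f_j=e^{ik_jx}$ we have
\[
Df_j=i\int_0^{k_j}e^{i(k_j-l_j)x+il_jx'}\diff l_j .
\]
Integration against $g=e^{ik_0x'}$ imposes $k_0+\sum l_j=0$. Suppose that $|k_1|$ is the largest of $|k_1|,\dots,|k_n|$, and use this constraint to eliminate $l_1$. Then the symbol of the operator is bounded by $2\pi|k_2\cdots k_n|$, and the output frequency $\sum(k_j-l_j)$ is bounded by $n|k_1|$. Young's inequality and $\|\hat g\|_{L^1}\le C\|g\|_{H^{s-1}}$ prove the claim.

If $X=\id+\eta$, then conjugation by $X$ replaces $Df$ by $Df/(1+D\eta)$ and $\mathrm dx'$ by $(1+\eta'(x'))\diff x'$, and it preserves $f_x(x')\diff x'$. Since $\Hi f=\frac1\pi\int\log|x-x'|f_x(x')\diff x'$ for test functions, we also have
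\[
\Hi_Xf=\Hi f+\frac1\pi\int\log(1+D\eta)\,f_x(x')\diff x'.
\]
By \eqref{multi}, all the operators are given by convergent power series for small $\eta$ and small arguments. Near any $X_0\in\Df_M$, we use $F_X[f]=F_{X\circ X_0^{-1}}[f\circ X_0^{-1}]\circ X_0$, in which the compositions with $X_0^{\pm1}$ are bounded linear maps. The last statement follows by homogeneity.
\end{proof}

If $X$ is the flow of $\rho\vp+\sigma\mathcal A[\vp]$ and $U=\vp\circ X$, then \eqref{gen} is equivalent, for small $\vp\in C_tH^s$, to the ODE
\begin{equation}\label{ode}
X_t=\rho U+\sigma\mathcal A_X[U],\qquad U_t=\Hi_XU+\sigma\mathcal B_X[U].
\end{equation}
This gives local existence and uniqueness. In the same way, \eqref{cub} is equivalent to $X_\tau=\kappa a_X[U]$, $U_\tau=\kappa b_X[U]$. Hence \eqref{cub} has a unique maximal solution, whose $H^s$-norm is unbounded if $T^*<\infty$. If $v_0\in H^{s+1}$, then the translates of $v_0$ form a $C^1$ curve in $H^s$. By smooth dependence on the data, so do the translates of $(X-\id,U)$, and therefore $v\in C([0,T^*);H^{s+1})$.

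\subsection{Averaging}
Let $Z=U+i\Hi_XU$ and $Y=X+\rho\Im Z$. From \eqref{ode}, Lemma~\ref{lem:analytic}, and $\Hi_X^2=-\mathbf I$, we get
\begin{equation}\label{YZ}
Z_t=-iZ+i\rho\,a_X[U]+\sigma\big(\mathcal B_X[U]+i\Hi_X\mathcal B_X[U]+i\mathcal K_X[\mathcal A_X[U],U]\big).
\end{equation}
The terms that are linear in $Z$ cancel in $Y_t$. Substituting $U=\Re Z$ and $X=Y-\rho\Im Z$, we obtain an analytic system of the form
\[
Y_t=\kappa\,a_Y[\Re Z]+O(Z^3),\qquad Z_t=-iZ+i\rho\,a_Y[\Re Z]+O(Z^3).
\]
With $Z=\ve e^{-it}\psi$ and $p=(Y,\psi)$, it becomes
\[
p_t=\ve F_1(t,p)+\ve^2F_2(t,p)+O(\ve^3),\qquad F_1=\big(0,\ i\rho e^{it}a_Y[\Re(e^{-it}\psi)]\big).
\]
The $F_j$ are $2\pi$-periodic in $t$. For small $\ve$, all bounds are uniform on the convex set $\mathcal O_M=\Df_M\times\{\|\psi\|_{H^s}\le M\}$. Since $a_Y$ is quadratic, $F_1$ has mean zero. Let $G_1=\int_0^tF_1$, let $F^0(p)$ be the time average of $F_2-(\partial_pG_1)F_1$, and let $G_2=\int_0^t[F_2-(\partial_pG_1)F_1-F^0]$, where $p$ is held fixed in the integrals. Then the $G_j$ are periodic, and
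\[
\frac{\mathrm d}{\mathrm dt}\big[p-\ve G_1(t,p)-\ve^2G_2(t,p)\big]=\ve^2F^0(p)+O(\ve^3).
\]
The first component of $F^0$ is $\frac\kappa2(a_Y[\Re\psi]+a_Y[\Im\psi])$.

Let $p^0=(Y^0,\psi^0)$ solve $p^0_\tau=F^0(p^0)$ with $p^0(0)=(\id,2\P v(0))$. Suppose that $p^0\in\mathcal O_{M'}$ on $[0,T']$, where $T'\le T$. Since $p(0)-p^0(0)=O(\ve_1)$, Gronwall's inequality shows that for small $\ve_1$ the solution $p$ exists, stays in $\mathcal O_{2M'}$, and satisfies
\begin{equation}\label{lag}
\|X(t)-Y^0(\ve^2t)\|_{H^s}+\|\psi(t)-\psi^0(\ve^2t)\|_{H^s}\le C(M',T)\,\ve_1,\qquad0\le t\le T'/\ve^2 .
\end{equation}
Define $\Psi^\ve=\ve^{-1}e^{it}\P\vp=\frac12\psi\circ X^{-1}$ and $\Psi=\frac12\psi^0\circ(Y^0)^{-1}$. Then
\begin{equation}\label{eul}
\Psi^\ve(t)-\Psi(\ve^2t)=\Big[\tfrac12(\psi-\psi^0)+\Psi\circ Y^0-\Psi\circ X\Big]\circ X^{-1}.
\end{equation}
By the continuity of composition and the compactness of the orbit of $p^0$, this difference tends to zero in $H^s$ as $\ve_1\to0$, uniformly in $t$. In particular, $\P\Psi=\Psi$.

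\subsection{Proofs of Theorems \ref{thm:approx} and \ref{thm:compare}}
We first identify $\Psi$. For $f=\P f$, one has the identity \cite[Appendices B and C]{HMSZ}
\begin{equation}\label{cx}
\P\mathcal N_3[f+f^*]=-\px\P\big[i|f|^2f_x+f\,|\px||f|^2\big].
\end{equation}
Let $q(t,f)=\px\P\big[-\frac i2e^{-it}f^2+ie^{it}|f|^2\big]$. By \eqref{gen} and \eqref{cx},
\[
\Psi^\ve_t=\ve\rho\,q_t(t,\Psi^\ve)-\ve^2\sigma\,\P\mathcal N_3[2\Re\Psi^\ve]+O(\ve^4)\quad\text{in }H^{s-1}.
\]
Hence, in $H^{s-2}$,
\begin{equation}\label{enf}
\frac{\mathrm d}{\mathrm dt}\big[\Psi^\ve-\ve\rho\,q(t,\Psi^\ve)\big]=-\ve^2\rho^2\big[(\partial_fq)q_t\big](t,\Psi^\ve)-\ve^2\sigma\,\P\mathcal N_3[2\Re\Psi^\ve]+O(\ve^3).
\end{equation}
Here $(\partial_fq)q_t$ is a trigonometric polynomial in $t$ whose coefficients are continuous from $H^s$ to $H^{s-2}$. Its mean is
\[
\px\P\big[if\,\P(|f|^2)_x-i|f|^2f_x-if\,(\mathbf I-\P)(|f|^2)_x\big]=\P\mathcal N_3[f+f^*].
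\]
We take $\vp_0=v(0)$, integrate \eqref{enf} over $[0,\tau/\ve^2]$, and let $\ve\to0$. The Riemann-Lebesgue lemma shows that $2\Re\Psi$ solves \eqref{cub}. By uniqueness, $\Psi=\P v$.

It follows that, as long as $p^0$ exists in $[0,T]$, the map $Y^0$ is the flow of $\frac\kappa2(a[v]+a[\Hi v])$ and $\psi^0=2(\P v)\circ Y^0$. So $p^0$ stays in $\mathcal O_{M'}$ with $M'=M'(M,T)$, and we may take $T'=T$. Since $\vp-\ve e^{t\Hi}v=2\ve\Re[e^{-it}(\Psi^\ve-\Psi)]$, Theorem~\ref{thm:approx} follows from \eqref{lag}, \eqref{eul}, and \eqref{comp}.

The upper bounds in Theorem~\ref{thm:compare} are now immediate. For the lower bounds, let $f=\P v_0$. For each fixed $t$, \eqref{enf} gives
\[
\ve^{-2}e^{it}\P(\vp-u)\to\big(m-\sqrt{m^2+1}\big)\big[q(t,f)-q(0,f)\big]\quad\text{in }H^{s-2}.
\]
The functions $1,e^{it},e^{-it}$ are linearly independent. Therefore, if $\liminf\ve^{-2}\sup_t\|\vp-u\|_{H^r}$ is finite then $(f^2)_x\in H^r$, and if it is zero then $f=0$. For $\hat v_0(k)=(1+|k|)^{-s-3/2}$, the Fourier transform of $f^2$ is at least $ck^{-s-3/2}$ for $k\ge1$, so $(f^2)_x\notin H^s$. This proves Theorem~\ref{thm:compare}.

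\section{A multiple-scale solution and error estimates}\label{sec:ms}

From now on we consider
\begin{equation}\label{bh1}
u_t+uu_x=\Hi u,
\end{equation}
to which \eqref{bh} reduces on multiplying $u$ by a constant. Its $H^\infty$-solutions conserve the $L^2$-norm and persist as long as $\|u_x\|_{L^\infty}$ is bounded.

\subsection{Equations along characteristics}
Let $X(\xi,t)$ be the flow of $u$, let $J=X_\xi$, and let a dot denote $\partial_t+u\px$. We regard each quantity as a function of $x$ or of $\xi$, as convenient. Set
\[
Z=u+i\Hi u,\qquad W=Z_x=w+ih,\qquad Q(x,x')=W(x)-DZ(x,x'),\qquad a=a[u].
\]
From \eqref{YZ} with $\rho=1$ and $\sigma=0$, we have
\begin{equation}\label{char}
\dot J=wJ,\qquad \dot Z=-iZ+ia,\qquad \dot W=-iW-wW+ia_x .
\end{equation}
The equation for $Z$ was used by Castro, C\'ordoba, and Gancedo \cite{CCG}. In Appendix~\ref{app:id} we show that
\begin{equation}\label{axx}
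a_{xx}=-\Im(W^*W_x)+R,\qquad R=\frac3{2\pi}\int\frac{|Q(x,x')|^2}{(x-x')^2}\diff x'.
\end{equation}
Differentiating the last equation in \eqref{char} and using $-w_xW-i\Im(W^*W_x)=-wW_x$, we get
\begin{equation}\label{curv}
\big(e^{it}J^3W_x\big)^{\textstyle\cdot}=ie^{it}J^3R .
\end{equation}
A related equation for the curvature of a vortex patch appears in \cite{KL}.

The following picture motivates the construction. If $W$ varies slowly with $\log|x|$, then $R$ is small. As $x$ moves in from infinity, $W$ traces a curve in the complex plane. By \eqref{curv}, the tangent to this curve rotates uniformly in time and is scaled by $J^{-2}$. By \eqref{axx}, the mean stretching rate $a_x$ is twice the area that the curve sweeps out clockwise. We take the curve to be a nearly polygonal spiral with rapidly growing sides, so that each side is shortened by the one before it.

\subsection{Initial data}
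We use four parameters, chosen in this order: $\theta$ small, $L=e^N$ large, $\mu$ small, and $\alpha$ small. None of them depends on $\ve$ or on the smoothing length $\delta$ below. Until Section~\ref{sec:end}, constants without a subscript, including those in $O(\cdot)$, are absolute. The constants $C_\theta,C_L,C_\mu$ may depend on the indicated parameter and on earlier ones.

In Sections~\ref{sec:ms} and~\ref{sec:exp}, the slow time is $\tau=\mu^2t$. Let
\[
y_k=-kN,\qquad \tau_k=L^{2k+1}\qquad(k\ge0).
\]
Given a small $\ve$, define $K\ge2$ by $\tau_{K-1}\le\mu^2\ve^{-2}<\tau_K$. Let $\vt$ be the Lipschitz function with
\[
\vt=\frac\pi2-\mu\ \text{ on }[1,\infty),\qquad \vt'=-\frac\pi{18}\ \text{ on }\bigcup_{k\ge0}[y_k,y_k+1],\qquad\vt'=0\ \text{ elsewhere}.
\]
Let $\chi$ vanish for $y\le y_K-1$, equal $1$ for $y\ge y_K$, and be linear in between. Put
\[
\zeta_0(y)=\mu\chi(y)e^{y+i\vt(y)},\qquad\lambda(y)=e^{(y-y_K)/\alpha}.
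\]
We solve \eqref{bh1} with data $u_0=\Re Z_0$, where
\begin{equation}\label{data}
Z_0(x)=-i\int\frac{\zeta_0(y)\diff y}{\lambda(y)[1-i\lambda(y)(x+i\delta)]},\qquad
Z_0'(x)=\int\frac{\zeta_0(y)\diff y}{[1-i\lambda(y)(x+i\delta)]^2},
\end{equation}
and $\delta>0$ is small, depending on all the other parameters and on $\ve$. The function $Z_0$ has positive spectrum, so $Z_0=u_0+i\Hi u_0$, and $(x\px)^jZ_0\in H^\infty$ for all $j$. Since $x\px$ commutes with $\Hi$, the usual energy estimates give $(x\px)^ju\in C_tH^\infty$. In particular, $(1+x^2)W_x$ is bounded on compact intervals of existence.

To each label $\xi$ we attach
\[
r=|\xi+i\delta|,\qquad y=y_K-\alpha\log r,
\]
so that $y$ increases toward small scales. We define
\[
\zeta=-\alpha^{-1}(\xi+i\delta)e^{it}J^2W_\xi,\qquad g=\mu e^yJ^{-2},\qquad G(\xi)=g(\xi)+\alpha\int_{|\xi|}^\infty\frac{g(\xi')}{r(\xi')}\diff\xi'.
\]
At $t=0$, writing $\xi+i\delta=re^{i\omega}$, we find from \eqref{data} that
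\[
\zeta=\int\zeta_0(y+\alpha p)\,k(e^{p+i\omega})\diff p,\qquad k(z)=-z\partial_z(1-iz)^{-2}.
\]
The kernel $k(e^{p+i\omega})$ has integral $1$ and is $O(e^{-|p|})$, uniformly for $0\le\omega\le\pi$. Since $|\zeta_0'|\le C\mu e^y$, it follows that
\begin{equation}\label{zeta0}
\zeta(\xi,0)=\zeta_0(y)+O(\alpha\mu e^y).
\end{equation}

\subsection{Bootstrap assumptions}
For $y\ge1$, let $F_-(y,\tau)=1+\frac1{40}\min(\tau,\theta)(e^y-e)$. Define
\[
\beta(y,\tau)=\begin{cases}(1+L^{-5}\tau e^{2y})^{-3/4}&\text{if }y\le1,\\ \beta(1,\tau)F_-(y,\tau)^{-3/2}&\text{if }y\ge1.\end{cases}
\]
We assume that the solution exists on $[0,t_1]$, where $t_1\le\ve^{-2}$, and that on this interval
\begin{align}
|\zeta-\zeta_0(y)|&\le\sqrt\alpha\,\mu e^y&&\text{for all }\xi,\label{H1}\\
|\log J(\xi)-\log J(\xi')|&\le\sqrt\alpha&&\text{if }\tfrac12\le r(\xi)/r(\xi')\le2,\label{H2}\\
J^{-2}&\le500\,\beta(y,\tau)&&\text{if }\xi\ge\delta/\alpha .\label{H3}
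\end{align}
We will show that each bound then holds with its right-hand side halved. The halved bounds hold at $t=0$. The suprema of the ratios of the two sides are continuous in time, where for \eqref{H1} we use the decay of $W_x$. Moreover, the bounds control $\|W\|_{L^\infty}$ for fixed $\delta$. By continuity, the solution will therefore exist and satisfy \eqref{H1}--\eqref{H3} on $[0,\ve^{-2}]$.

On $\xi\ge\delta/\alpha$ we use $y$ as a coordinate. For small $\delta$, its range contains $(-\infty,1]$. There $G$ is comparable to $g+\int_{-\infty}^yg\diff y'$, and \eqref{H3} gives
\begin{equation}\label{gG}
\begin{aligned}
g&\le C\mu e^y\beta(y,\tau),& G&\le C_L\mu\min(e^y,\tau^{-1/2})&&\text{if }y\le1,\\
g&\le C_\theta\mu e^{-y/2}\beta(1,\tau),\quad& G&\le C_L\mu\tau^{-1/2}&&\text{if }y\ge1,\ \tau\ge\theta .
\end{aligned}
\end{equation}
The second line also holds for all $t\ge1$, with constants $C_\mu$.

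\subsection{Pointwise estimates}
Fix a time, and translate $x$ so that $X(0,t)=0$. Let $\ell=\delta J(0,t)$ and
\[
d(x)=|x+i\ell|,\qquad\Lambda=\max\Big(\frac{d(x)}{d(x')},\frac{d(x')}{d(x)}\Big),\qquad\nu=\min\Big(1,\frac{|x-x'|}{d(x)}\Big).
\]
Iterating \eqref{H2} gives $J(\xi')\le2J(\xi)\max(r/r',r'/r)^{2\sqrt\alpha}$, where $r'=r(\xi')$. On integrating $J$, we find that $d$ is comparable to $rJ$. Together with \eqref{H1}, this yields
\begin{equation}\label{slow}
g(x')\le C\Lambda^{1/10}g(x),\qquad G(x')\le C\Lambda^{1/10}G(x),\qquad|W_x|\le C\alpha g/d,\qquad|W|\le CG .
\end{equation}

\begin{lemma}\label{lem:ker}
With $g,G,d$ evaluated at $x$, we have
\begin{align}
|W(x)-W(x')|&\le C\alpha g\,\nu\Lambda^{1/5},& R&\le C\alpha^2g^2/d,\label{k1}\\
|a_x(x)-a_x(x')|&\le C\alpha gG\,\nu\Lambda^{3/10},&|\dot R|&\le C\alpha^2g^2G/d.\label{k2}
\end{align}
\end{lemma}

\begin{proof}
We use two elementary facts for $0\le p\le1/2$, which follow from the local integrability of $|x|^{-p}$. The mean of $\nu\Lambda^p(x,\cdot)$ over the interval from $x$ to $x'$ is at most $C\nu\Lambda^p(x,x')$, and
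\begin{equation}\label{elem}
\int\frac{\nu^2\Lambda^p}{(x-x')^2}\diff x'\le\frac C{d(x)}.
\end{equation}

If $|x-x'|\le d(x)/2$, or if $x$ and $x'$ have the same sign, the first bound in \eqref{k1} follows by integrating \eqref{slow}. The general case reduces to these and to $x'=-x$. The holomorphic function $(z+i\ell)W'(z)$ is the Poisson integral of its boundary values, which are $O(\alpha g)$. The weights $|z+i\ell|^{\pm1/10}$ are comparable to the positive harmonic functions $\Re(\ell-iz)^{\pm1/10}$. Hence \eqref{slow} gives $|W'(z)|\le C\alpha g(x)/d(x)$ on the upper semicircle $|z|=|x|$, and we integrate along this semicircle. Averaging the bound just proved, and the bound for $W$, gives
\begin{equation}\label{Qb}
|Q|\le C\alpha g\,\nu\Lambda^{1/5},\qquad|DZ|\le CG\Lambda^{1/10}.
\end{equation}
The bound for $R$ follows from \eqref{elem}.

By \eqref{axx}, we now have $|a_{xx}|\le C\alpha gG/d$. So for the first bound in \eqref{k2} it again suffices to take $x'=-x$. Write $w_\pm=w(\pm x)$ and $D_\pm=Du(\pm x,z)$ for $z\in\R$. Then
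\[
a_x(\pm x)=\frac1\pi\int\frac{D_\pm(w_\pm-D_\pm)}{\pm x-z}\diff z .
\]
By \eqref{Qb}, the region $|z|\le2|x|$ contributes $O(\alpha gG)$ to each integral. For $|z|>2|x|$,
\[
D_+-D_-=\frac{2x}{x-z}\big[Du(x,-x)-D_-\big]=O\big(\alpha g\,|x/z|^{4/5}\big),
\]
so the difference of the two integrands is
\[
(w_+-w_-)\frac{D_+}{x-z}+O\big(\alpha gG\,|x|^{7/10}|z|^{-17/10}\big).
\]
The last term integrates to $O(\alpha gG)$. So does the first, since $w_+-w_-=O(\alpha g)$ and
\[
\int_{|z|>2|x|}\frac{D_+}{x-z}\diff z=\pi h(x)-\mathrm{p.v.}\!\int_{|z|<2|x|}\frac{w(x)-\Re Q(x,z)}{x-z}\diff z=O(G).
\]

Finally, let both $x$ and $x'$ move with the flow. By \eqref{char},
\[
\dot Q=-iQ-W\Re Q-Q\,Du+i(a_x-Da).
\]
The term $-iQ$ does not change $|Q|^2$, and the other terms are $O(\alpha gG\nu\Lambda^{3/10})$. The logarithmic time derivative of the measure $\mathrm dx'/(x-x')^2$ is $w(x')-2Du=O(G\Lambda^{1/10})$. The bound for $\dot R$ now follows from \eqref{elem} with $p=1/2$.
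\end{proof}

\subsection{Error estimates}
We can now improve the first two bootstrap assumptions.

\begin{lemma}\label{lem:err}
The bounds \eqref{H1} and \eqref{H2} hold with $C_\mu\alpha$ in place of $\sqrt\alpha$.
\end{lemma}

\begin{proof}
With all times restricted to $[0,t_1]$, we claim that for every $\xi$
\begin{equation}\label{Eb}
\int_0^1g\diff t+\sup_{t\ge1}g+\int_{t\ge1}gG\diff t\le C_\mu .
\end{equation}
By \eqref{H2}, and since $\alpha^{-\sqrt\alpha}\le C$, the values of $g$ and $G$ at $\xi$ are at most $C$ times their values at $\max(|\xi|,\delta/\alpha)$. So we may assume that $\xi\ge\delta/\alpha$. Then \eqref{Eb} follows from \eqref{gG}, except for the first term when $y\ge1$. In that case, \eqref{H3} gives
\[
\int_0^1g\diff t\le C\mu e^y\int_0^1\big[1+\tfrac1{40}\mu^2t(e^y-e)\big]^{-3/2}\diff t\le C_\mu .
\]

By \eqref{curv}, we have $\dot\zeta=ie^{it}B$ with $B=-\alpha^{-1}(\xi+i\delta)J^3R$. Lemma~\ref{lem:ker} gives $|B|\le C\alpha\mu e^yg$ and $|\dot B|\le C\alpha\mu e^ygG$. We integrate directly for $t\le1$, and by parts for $t\ge1$. The claim for \eqref{H1} then follows from \eqref{Eb} and \eqref{zeta0}.

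For \eqref{H2}, let $[f]=f(\xi)-f(\xi')$. Lemma~\ref{lem:ker} gives $[W]=O(\alpha g)$ and $[a_x]=O(\alpha gG)$. By \eqref{char},
\[
\partial_t[\log J]=[w]=O(\alpha g),\qquad\partial_t[\log J+h]=[a_x-wh]=O(\alpha gG).
\]
We use the first equation for $t\le1$ and the second for $t\ge1$, and apply \eqref{Eb}.
\end{proof}

\section{Expansion estimates and breaking}\label{sec:exp}

It remains to improve \eqref{H3}. We work on $\xi\ge\delta/\alpha$, with the coordinate $y$.

\subsection{The mean stretching rate}
We have $W_y=e^{-it}J^{-2}\zeta\,(1-i\delta/\xi)$, so \eqref{H1} gives
\begin{equation}\label{Wy}
W_y=e^{-it}g\big(\chi e^{i\vt}+O(\sqrt\alpha)\big).
\end{equation}
By \eqref{axx} and \eqref{k1}, $\partial_ya_x=-\Im(W^*W_y)+O(\alpha g^2)$. Both $W$ and $a_x$ vanish as $y\to-\infty$. With $y_-=\min(y,1)-18N$, it follows that $\partial_ya_x=P+E$, where
\begin{gather*}
P=\chi(y)g(y)\int_{y_-}^y\chi(y')g(y')\sin\big[\vt(y')-\vt(y)\big]\diff y',\\
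|E|\le g(y)\int_{-\infty}^{y_-}g(y')\diff y'+C\sqrt\alpha\,gG .
\end{gather*}
The angle in the first integral lies in $[0,\pi]$, so $P\ge0$.

For $y'\le y\le1$, we have
\[
\int_0^\tau e^{y+y'}\beta(y,\tau')\beta(y',\tau')\diff\tau'\le C\min\big(\tau e^{y+y'},\,L^5e^{-(y-y')/2}\big).
\]
We integrate over $y'\le y-18N$, use \eqref{gG}, and take $\alpha$ small. For $y\le1$, this gives $\int_0^t|E|\diff t'\le CL^{-4}\min(\tau e^{2y},1)$. For $y\ge1$, it gives $\int_{\theta/\mu^2}^t|E|\diff t'\le C_\theta L^{-4}e^{-y/2}$. Hence
\begin{equation}\label{Eint}
\begin{aligned}
\int_0^t\!\!\int_{-\infty}^y|E|\diff y'\diff t'&\le CL^{-4}\log(2+\tau e^{2y})&&\text{if }y\le1,\\
\int_{\theta/\mu^2}^t\int_1^y|E|\diff y'\diff t'&\le C_\theta L^{-4}&&\text{if }y\ge1,\ \tau\ge\theta .
\end{aligned}
\end{equation}

In the region where $y\le1$ or $\tau\ge\theta$, \eqref{gG} gives $|W|\le C_L\mu(1+\tau)^{-1/2}\le1/2$ and $|a_x|\le C_L\mu^2(1+\tau)^{-1}$. By \eqref{char}, $\partial_t\log[J(1+h)]=a_x/(1+h)$ at fixed $y$. So on any time interval $[t',t'']$ in this region,
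\begin{equation}\label{guide}
\Big|\log\frac{J(y,t'')}{J(y,t')}-\int_{t'}^{t''}a_x\diff t\Big|\le C_L\mu .
\end{equation}
Let $\Phi(y,\tau)=\int_0^t\int_{-\infty}^yP\diff y'\diff t'$. For large $L$ and small $\mu$, \eqref{Eint} and \eqref{guide} imply that
\begin{equation}\label{JPhi}
|\log J-\Phi|\le L^{-3}\log(2+\tau e^{2y})\qquad\text{if }y\le1 .
\end{equation}

\subsection{The outer scales}

\begin{lemma}\label{lem:outer}
For $y\le1$, we have $J^{-2}\le e^4\beta$.
\end{lemma}

\begin{proof}
Since $\vt$ is constant on $[y_{k+1}+1,y_k]$, only $y'\le y_{k+1}+1$ contributes to $P(y)$ when $y\le y_k$. Thus $\Phi(y_k,\tau)\le C\tau L^{-2k-1}$, and by \eqref{JPhi},
\begin{equation}\label{frozen}
\Phi+|\log J|\le C\qquad\text{if }y\le y_k,\ \tau\le\tau_k .
\end{equation}
Let $k\ge1$ satisfy $\tau_k\le\mu^2t_1$, so that $k\le K-1$. Let $p_k$ be the integral of $P\diff y\diff t$ over $y_k\le y\le y_{k-1}$, $\tau\le\tau_k$. On this rectangle $\log J\le p_k+C$, by \eqref{JPhi} and \eqref{frozen}. In the integral defining $p_k$, we keep only $y\in[y_{k-1}-1,y_{k-1}]$ and $y'\in[y_k-1,y_k]$. There $\chi=1$ and $\vt(y')-\vt(y)=\pi/18$, so
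\[
p_k\ge c\,\tau_k\cdot L^{1-k}e^{-2p_k}\cdot L^{-k}=cL^2e^{-2p_k}.
\]
For large $L$, this forces $p_k\ge\frac9{10}N$.

Fix $y\le1$ and $\tau$, and put $z=L^{-5}\tau e^{2y}$. The number of integers $k\ge1$ with $y_{k-1}\le y$ and $\tau_k\le\tau$ is at least $(\log z-2)/(2N)$. Since $P\ge0$, we get $2\Phi\ge\frac9{10}\log(1+z)-3$. For large $L$, we also have $2L^{-3}\log(2+L^5z)\le\frac1{10}\log(1+z)+1$. The lemma now follows from \eqref{JPhi}.
\end{proof}

\subsection{The inner scales}
For $y\ge1$ the slope need not be small at first, and averaging does not apply. Instead, we use a Riccati equation. A subscript $o$ denotes the value at $y=1$.

\begin{lemma}\label{lem:inner}
For $y>1$, we have $J/J_o\ge\frac12F_-^{3/4}$.
\end{lemma}

\begin{proof}
Suppose first that $\tau\le\theta$. For $y\le1$ we have $\Phi\le C\theta$, so \eqref{JPhi} gives $J=1+O(\theta)$. Let $\phi=t+\mu$. By \eqref{Wy},
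\[
W_o=i\mu e^{-i\phi}\big(\Omega+O(\theta)\big),\qquad\Omega=\int_{-\infty}^1\chi(y)e^{y+i\vt(y)-i\vt(1)}\diff y .
\]
Here $|\Omega|\le e$ and $\Im\Omega\ge(1-e^{-1})\sin(\pi/18)-eL^{-18}\ge1/10$. We claim that
\begin{equation}\label{I}
I(t):=\int_0^tJ_o^{-2}\sin\phi\diff t'\ge\frac{\mu t}{20}.
\end{equation}
For $t\le1$, this holds because $\sin\phi\ge\sin\mu$. For $t\ge1$, we integrate by parts:
\[
I=(1-\cos\phi)J_o^{-2}-(1-\cos\mu)+2\int_0^t(1-\cos\phi)\,w_oJ_o^{-2}\diff t'.
\]
We have $w_oJ_o^{-2}=\mu(\Re\Omega\,\sin\phi-\Im\Omega\,\cos\phi)+O(\mu\theta)$. The product of the leading term with $2(1-\cos\phi)$ has mean $\mu\Im\Omega$, and the integral of its oscillatory part is $O(\mu\operatorname{dist}(t,2\pi\mathbb Z))$. Therefore
\[
I\ge\sin^2(\phi/2)-C\mu|\sin(\phi/2)|-C\mu^2+\mu t\big(\tfrac1{10}-C\theta\big)\ge\mu t\big(\tfrac1{10}-C\theta\big)-C\mu^2 .
\]
We fix $\theta$ so small that $C\theta\le1/40$ and $\frac12\le J_o^{-2}\le2$. Then \eqref{I} holds for small $\mu$.

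Let $S=\int_1^yg\diff y'$, with initial value $S_0=\mu(e^y-e)$. By \eqref{Wy}, $w=w_o+(\sin\phi+O(\sqrt\alpha))S$. Since $\dot g=-2wg$, we get
\[
\dot S=-2w_oS-\big(\sin\phi+O(\sqrt\alpha)\big)S^2 .
\]
Hence $F=S_0/(J_o^2S)$ satisfies $F(0)=1$ and $\dot F=S_0J_o^{-2}(\sin\phi+O(\sqrt\alpha))$. By \eqref{I}, $F\ge1+\mu tS_0/40=F_-$ for small $\alpha$. It follows that $S\le2S_0/F_-$ and $\int_0^tS\diff t'\le(80/\mu)\log F_-$. Since
\[
\partial_t\log(J/J_o)=w-w_o=\dot F/F+O(\sqrt\alpha\,S),
\]
we conclude that $J/J_o\ge F_-^{3/4}$ for $\tau\le\theta$, if $\alpha$ is small.

For $\tau\ge\theta$, we subtract the estimates \eqref{guide} at $y$ and at $1$, and use $P\ge0$ and \eqref{Eint}. This shows that $\log(J/J_o)$ falls below its value at $\tau=\theta$ by at most $C_\theta L^{-4}+C_L\mu\le\log2$.
\end{proof}

Lemmas~\ref{lem:outer} and~\ref{lem:inner} give $J^{-2}\le4e^4\beta<250\beta$. Together with Lemma~\ref{lem:err}, this closes the bootstrap for small $\alpha$.

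\subsection{Proof of Theorem \ref{thm:break}}\label{sec:end}
The parameters $\theta,L,\mu,\alpha$ are now fixed, and constants may depend on them. Thus $L^{-K}$ is comparable to $\ve$.

\textbf{The slope.} By \eqref{gG} and \eqref{slow}, we have
\begin{equation}\label{decay}
\|W(t)\|_{L^\infty}\le Ct^{-1/2}\qquad\text{for }1\le t\le\ve^{-2}.
\end{equation}
If $\tau_{k-1}\le\tau\le\tau_k$ with $1\le k\le K-1$, then \eqref{Wy} and \eqref{frozen} give $|W(y_k)-W(y_k-1)|\ge cL^{-k}$. Hence
\begin{equation}\label{lower}
\|W(t)\|_{L^\infty}\ge ct^{-1/2}\qquad\text{for }L\mu^{-2}\le t\le L^{-2}\ve^{-2}.
\end{equation}

\textbf{Low frequencies.} The function $[1-i\lambda(x+i\delta)]^{-1}$ has $L^2$-norm $O(\lambda^{-1/2})$, and its Fourier transform is $O(\lambda^{-1})$. Since $e^y=L^{-K}\lambda(y)^\alpha$, \eqref{data} gives $\|u_0\|_{L^2}+\|\hat u_0\|_{L^\infty}\le C\ve$. By conservation of the $L^2$-norm, $\|u(t)\|_{L^2}\le C\ve$. To estimate $\hat u$, we use \eqref{bh1} for $t\le1$. For $t\ge1$, we use the normal form of \cite{BH,HITW},
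\[
(\partial_t-\Hi)\big[u+\tfrac12|\px|(\Hi u)^2\big]=-|\px|\big[\Hi u\cdot\Hi(uu_x)\big],
\]
which follows from $2\Hi(u\Hi u)=(\Hi u)^2-u^2$. With \eqref{decay}, we obtain
\begin{equation}\label{low}
|\hat u(k,t)|\le C\ve+C|k|\ve^2(1+t^{1/2})\le C\ve(1+|k|).
\end{equation}

\textbf{High frequencies.} Fix $0\le T<1$, let $\ve$ be small, and let $(1-T)\ve^{-2}\le t\le\ve^{-2}$. Then \eqref{gG} and \eqref{H2} give, for all $\xi$,
\[
g\le C_T\,\ve\,e^{-|y-y_K|/2}=C_T\,\ve\,e^{-\alpha|\log r|/2}.
\]
By \eqref{frozen} with $k=K$, $J$ is comparable to $1$ at $r=1$. So $|\log d|\le(1+2\sqrt\alpha)|\log r|+C$, and \eqref{slow} gives $|W_x|\le C_T\ve\,\Gamma(d)$, where
\[
\Gamma(x)=|x|^{-1}\min\big(|x|^{\alpha/3},|x|^{-\alpha/3}\big).
\]
Since $\Gamma$ decreases with $|x|$, we get
\begin{equation}\label{dom}
|u_{xx}(X(0,t)+x,t)|\le C_T\,\ve\,\Gamma(x).
\end{equation}
We have $\Gamma\in L^1\cap L^p$ for $1/p=1-\alpha/4$, and $L^p\subset H^{1/2-1/p}$. Therefore
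\begin{equation}\label{Hs}
\|u(t)\|_{H^{s_*}}\le C_T\,\ve,\qquad s_*=\frac32+\frac\alpha4 .
\end{equation}

\textbf{Reversal of time.} The function
\[
u^\ve(x,t)=u\big(X(0,\ve^{-2})-x,\ \ve^{-2}-t\big)
\]
is an $H^\infty$-solution of \eqref{bh1} on $[0,\ve^{-2}]$. Its data $u_0^\ve$ satisfy $\|u_0^\ve\|_{H^{s_*}}\le C\ve$, and $u^\ve(x,\ve^{-2})=u_0(-x)$. By Lemma~\ref{lem:break}, if $\delta$ is small enough then $u^\ve$ breaks before time $\ve^{-2}+1$. This proves (1).

\textbf{The limit $\ve\to0$.} Let $v^\ve=u_0^\ve/\ve$. By \eqref{dom}, the functions $k^2\hat v^\ve(k)$ are uniformly bounded and equicontinuous. So $\hat v^\ve(k)$ converges for every $k\ne0$ along a sequence $\ve\to0$. By \eqref{low}, \eqref{Hs}, and dominated convergence, $v^\ve\to v_0$ in $H^s$ for all $s<s_*$, where $v_0\in H^{s_*}$.

Fix $s\in(3/2,s_*)$, and let $v$ be the solution of \eqref{cub} with $\kappa=1$ and data $v_0$. If $T^*>1$, then Theorem~\ref{thm:approx} continues $u^\ve$ in $H^s$ beyond time $\ve^{-2}+1$, which contradicts (1). If $T^*<1$, then Theorem~\ref{thm:approx} and \eqref{Hs} with $T=T^*$ show that $\|v\|_{H^s}$ is bounded on $[0,T^*)$, which is also impossible. Hence $T^*=1$. Finally, for each $T<1$, Theorem~\ref{thm:approx} gives
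\[
\ve^{-1}\big\|W\big((1-T)\ve^{-2}\big)\big\|_{L^\infty}\to\|(v_x+i\Hi v_x)(T)\|_{L^\infty}.
\]
The blow-up rate follows from \eqref{decay} and \eqref{lower}. This completes the proof of Theorem~\ref{thm:break}.

\appendix

\section{An integral identity}\label{app:id}

Here we prove \eqref{axx}. Let $p=w(x)-w(x')$ and $q=\Re Q=w(x)-Du$, so that $(x-x')\partial_{x'}q=q-p$. Differentiating $a$ twice with $x-x'$ held fixed, we get
\begin{align*}
a_{xx}&=\frac1\pi\int\frac{p^2}{(x-x')^2}\diff x'+\frac1\pi\int\frac{Du\,[w_x(x)-w_x(x')]}{x-x'}\diff x'\\
&=\frac1\pi\int\frac{p^2}{(x-x')^2}\diff x'+hw_x-wh_x+\frac1\pi\int\frac{q\,w_x(x')}{x-x'}\diff x'.
\end{align*}
Since $w_x(x')=-\partial_{x'}p$, integration by parts gives
\[
\int\frac{q\,w_x(x')}{x-x'}\diff x'=\int\frac{2pq-p^2}{(x-x')^2}\diff x',\qquad
0=\int\partial_{x'}\frac{q^2}{x-x'}\diff x'=\int\frac{3q^2-2pq}{(x-x')^2}\diff x'.
\]
Thus $a_{xx}=-\Im(W^*W_x)+\frac3\pi\int q^2(x-x')^{-2}\diff x'$. As a function of $x'$, the quotient $Q/(x-x')$ is bounded and holomorphic in the upper half-plane, and it is $O(|x'|^{-1})$ at infinity. The integral of its square therefore vanishes. So we may replace $q^2$ by $|Q|^2/2$, which gives \eqref{axx}.

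\section{Breaking of steep data}\label{app:break}

The following argument is of a standard type; compare \cite{SW}.

\begin{lemma}\label{lem:break}
Let $u_0=\Re Z_0$ be given by \eqref{data}, with all parameters other than $\delta$ fixed. If $\delta$ is sufficiently small, then the solution $\tilde u$ of \eqref{bh1} with data $u_0(-x)$ has lifespan less than $1$, and $\inf_x\tilde u_x\to-\infty$ at the end of it.
\end{lemma}

\begin{proof}
In this proof, constants may depend on everything except $\delta$. Let $M(t)=-\inf_x\tilde u_x$. For $y\ge1$ we have $\Re\zeta_0=\mu e^y\sin\mu$. Since $e^y=L^{-K}\lambda^\alpha$, \eqref{data} gives
\[
M(0)\ge u_0'(0)\ge c\delta^{-\alpha},\qquad\|u_0'\|_{L^\infty}\le C\delta^{-\alpha},\qquad\|u_0\|_{H^3}\le C\delta^{-2}.
\]
Consider a time interval starting at $0$ on which $\|\Hi\tilde u_x\|_{L^\infty}\le M^2/2$. Along characteristics, the derivative of $\tilde u_x$ is $-\tilde u_x^2+\Hi\tilde u_x$. So, for almost every $t$,
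\[
M'\ge\frac12M^2,\qquad\frac{\mathrm d}{\mathrm dt}\sup_x\tilde u_x\le\frac12M^2\le M'.
\]
Hence $\|\tilde u_x\|_{L^\infty}\le CM$ and $\int_0^tM\diff t'\le2\log[M(t)/M(0)]$. The $H^3$-energy estimate then gives $\|\tilde u\|_{H^3}\le M^C$. By the logarithmic inequality for the Hilbert transform,
\[
\|\Hi\tilde u_x\|_{L^\infty}\le C(1+\|\tilde u_x\|_{L^\infty})\log(2+\|\tilde u\|_{H^3})\le CM\log M\le M^2/4
\]
if $\delta$ is small. The same bound holds at $t=0$, so by continuity these estimates hold throughout the lifespan. The lifespan is therefore at most $2/M(0)<1$. Since $\|\tilde u_x\|_{L^\infty}\le CM$ must be unbounded and $M$ is increasing, $M\to\infty$.
\end{proof}

\end{document}
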